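\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Geometric control does not imply unique continuation\\
for waves with time-dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study unique continuation for the wave equation with a potential that
depends on both time and position. For time-independent potentials, the
geometric control condition guarantees that a wave is determined by its
observation. It has been a long-standing question whether the same holds for
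time-dependent ones. We show that it does not, in any space dimension
$n\geq2$, even if the potential is real and smooth. For a bounded convex domain
observed on its whole boundary we find the exact threshold: uniqueness holds
for all potentials if and only if the observation time is at least twice the
circumradius. Geometric control only asks for a time exceeding the diameter.
On the flat torus we construct an observation region that satisfies the
geometric control condition and never sees a certain nonzero time-periodic
wave. The waves are built from packets of plane waves, each switched on by a
source hidden inside the others.
\end{abstract}

\section{Introduction}

We consider the wave equation
\begin{equation}
\Box u+V(t,x)u=0,\qquad \Box\equiv\partial_t^2-\Delta, \label{E:wave}
\end{equation}
with a bounded potential $V$. The variable $x$ ranges over a bounded domain
$\Omega\subset\R^n$ or over the torus $\T^n=\R^n/\mathbb{Z}^n$, and $n\geq2$
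throughout. The wave is observed during a time interval of length $T$. In a
domain one records its Cauchy data on $\partial\Omega$; on the torus one records
its values on an open set $\omega$. A solution for which the record is zero
will be called \textbf{invisible}. We say that \textbf{unique continuation}
holds if the only invisible solution is zero.

This property is the uniqueness statement for the inverse source problem. It
is also necessary for controllability. Indeed, let $u$ be invisible, and let
$y$ be a wave driven by an arbitrary control acting on the observed set. By
Green's formula, $\int(y_tu-yu_t)\,dx$ does not depend on time. Hence, if
$u\neq0$, the states that can be reached from rest are not even dense.

The \textbf{geometric control condition} requires that every ray of geometric
optics reach the observed set within the time $T$. For time-independent
coefficients it implies unique continuation, together with a stability
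estimate, by the work of Rauch and Taylor \cite{RT} and of Bardos, Lebeau, and
Rauch \cite{BLR}. For a smooth time-dependent potential the same microlocal
argument still shows that the invisible solutions form a space of finite
dimension. The last step, which proves that this space is trivial, uses
invariance under time translations and is no longer available.

Time-dependent potentials are hard to avoid, since they appear whenever a
semilinear wave equation is linearized. For this reason unique continuation
for (\ref{E:wave}) is a recurring obstacle in the control and stabilization of
nonlinear waves; see \cite{DLZ,Zua,JL,LL}.

\section{Formulation of the problem}

The question we address is whether the geometric control condition implies
unique continuation for all bounded, or at least all smooth, potentials
$V(t,x)$. It has two versions. One may ask for uniqueness in the geometric
control time, or merely in some longer, possibly infinite, time. To our
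knowledge both have remained open; the difficulty is discussed in
\cite{Zua,JL,LL}.

The known positive results need additional assumptions. One group, due to
Tataru \cite{Tat}, Robbiano and Zuily \cite{RZ}, and H\"ormander \cite{H97},
requires analyticity of $V$ in time. It was applied to semilinear equations
under the geometric control condition in \cite{JL,LL}. The other group rests on
Carleman estimates with pseudoconvex weights \cite{H4,Ruiz,DZZ,Shao}. These
allow any bounded potential, but their geometric hypotheses are stronger than
geometric control (compare \cite{Miller}).

The gap is already visible for a smooth strictly convex domain observed on its
whole boundary. Let $D$ be the diameter of $\Omega$ and let $R$ be its
\textbf{circumradius}, the radius of the smallest closed ball containing it.
Geometric control holds for $T>D$, whereas Carleman estimates require $T>2R$.
The two numbers agree for centrally symmetric domains, but not in general. For
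a domain close to a regular simplex, $2R/D$ is close to $\sqrt{2n/(n+1)}$.

In the negative direction, uniqueness can fail across a surface that is not
pseudoconvex. Examples were given by Kumano-go \cite{Kum}, Alinhac \cite{Al},
and Alinhac and Baouendi \cite{AB}; see also Guisset and Shao \cite{GS}. These
are the results closest to ours. They deal with a single hypersurface rather
than with the geometric control condition, and the coefficients they produce
are complex-valued.

In this paper we answer both versions of the question in the negative, with
real $C^\infty$ potentials and solutions. For every bounded convex domain,
unique continuation holds for all potentials if and only if $T\geq2R$
(Theorem~\ref{T:convex}). Thus the time required by Carleman estimates is the
true one. On the torus, unique continuation can fail for $T=\infty$ although
$\omega$ has nearly full measure and an arbitrarily short geometric control
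time (Theorem~\ref{T:torus}).

Our construction resembles a device used by Do and Kunyansky \cite{DK} in
photoacoustic tomography. They generate a plane wave as the retarded potential
of a density placed where it can be handled, in their case on the measurement
surface. They also combine opposite directions of propagation, so that each
wave has to be followed only half of the way. We use this half-time argument in
Proposition~\ref{P:generic}. In our construction, we generate narrow packets of plane waves by densities placed
\emph{inside the support of the wave under construction}, where they can be
absorbed into the term $Vu$. A packet then needs only half of a ray, directed
either to the future or to the past. Several half-rays can hide one another's
starting points, although no complete ray escapes observation.

Three other ideas are borrowed. Layers of waves with growing frequency and
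decreasing amplitude are the classical tool of \cite{Kum,Al,AB}. The cyclic
arrangement of half-rays imitates Tartar's four-point configuration from the
theory of separately convex functions \cite{Tar}. The absorption of the density
is an instance of Gromov's algebraic inversion of underdetermined operators
\cite[Section 2.3.8]{Gro}.

Packets of plane waves are prepared in Section~\ref{S:packets}. In
Section~\ref{S:web} we assemble them into an exact solution supported near a
general set made of light rays. Section~\ref{S:geom} treats convex domains and
tori.

\section{Generating packets of plane waves by localized densities}
\label{S:packets}

Our aim here is to produce waves that travel along a given light ray and whose
densities are concentrated at its two ends. We need enough of them to prescribe
a Taylor polynomial at any chosen point of the ray.

Put $d=n+1$, $z=(t,x)$, and $\langle z,z'\rangle=tt'-x\cdot x'$. Lengths and
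distances are Euclidean, and $B(r)$ is the closed ball of radius $r$ about the
origin. A vector $\ell\neq0$ is null if $\langle\ell,\ell\rangle=0$. A
\textbf{null segment} is a set $z+[0,s]\ell$ with $\ell$ null and $s\geq0$;
single points are allowed.

A sequence of numbers indexed by $k\geq0$ is \textbf{tame} if it is $O(2^{Ck})$
for some $C$, and \textbf{negligible} if it is $O(2^{-Ck})$ for every $C$. A
sequence of functions $f_k$ is tame (negligible) on sets $Y_k$ if
$\sup_{Y_k}|\partial^\nu f_k|$ is tame (negligible) for each multi-index $\nu$.
The product of a tame and a negligible sequence is negligible.

Fix $m=d+2$. Let $J_zf$ be the Taylor polynomial of degree $m$ of $f$ at $z$,
regarded as a polynomial in the increment. If $\Box f=0$ near $z$, then $J_zf$
belongs to
\[
\cP=\cP_0\oplus\dots\oplus\cP_m,
\]
where $\cP_j$ is the space of real homogeneous polynomials $P$ of degree $j$
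with $\Box P=0$. Write $I=\dim\cP$.

The space $\cP_j$ is spanned by the powers $(\xi\cdot z)^j$ with real null
$\xi$. To see this, use the inner product $[P,Q]=P(\partial)Q$. If $P\in\cP_j$
is orthogonal to all these powers, then $P$ vanishes on the light cone. Hence
$P=\langle z,z\rangle P_1$, and $[P,P]=P_1(\partial)\Box P=0$.

Given a unit vector $e\in\R^n$, introduce the coordinates $\alpha=t-e\cdot x$,
$\beta=t+e\cdot x$, and the component $y\in\R^{n-1}$ of $x$ orthogonal to $e$.
Then
\[
\Box=4\partial_\alpha\partial_\beta-\Delta_y,\qquad
|z|^2=\tfrac12(\alpha^2+\beta^2)+|y|^2 .
\]
Consider the superpositions of plane waves
\begin{equation}
w=\operatorname{Re}\iint
\exp i\Big(a\alpha+\eta\cdot y+\frac{|\eta|^2}{4a}\beta\Big)
\varphi(a,\eta)\,da\,d\eta,\qquad
\varphi\in C_0^\infty\big((1,2)\times\R^{n-1};\mathbb{C}\big).
\label{E:packet}
\end{equation}
They solve $\Box w=0$. Together with all their derivatives, they decay faster
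than any power of $|(\alpha,y)|$, uniformly for bounded $\beta$.

The polynomials $J_0w$ fill all of $\cP$. Indeed, suppose that a linear
functional $\Phi$ on $\cP$ annihilates them. Since $\varphi$ is arbitrary,
\[
\sum_{j=0}^m\frac{i^j}{j!}\,\Phi\big((\xi\cdot z)^j\big)=0
\]
for $\xi$ in an open piece of the forward light cone. By analyticity this holds
on the whole forward cone, which is connected because $n\geq2$. By homogeneity
each term vanishes for all null $\xi$, so $\Phi=0$. We can therefore fix waves
$w_1,\dots,w_I$ of the form (\ref{E:packet}) such that the $J_zw_i$ form a basis
of $\cP$ for all $z$ in a small closed ball about the origin. We do this for
one direction $e$ and obtain the other directions by rotation.

Now fix $r\in(0,1/20]$ and $L>0$, and set
\[
\delta_k=r2^{-k-2},\qquad k\geq0 .
\]
Let $\sigma$ be a null segment of length at most $L$, and let $p\in\sigma$. In
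suitable coordinates centered at $p$, the segment is given by $\alpha=0$, $y=0$,
$\beta\in[\beta_-,\beta_+]$. Let $\chi$ be a smooth function supported in the
unit ball of $\R^n$ and equal to $1$ on the ball of radius $1/2$. Let
$\vartheta$ equal $1$ on $[\beta_--r,\beta_++r]$ and vanish outside
$[\beta_--2r,\beta_++2r]$, with derivatives bounded independently of $\sigma$.
Define
\begin{equation}
\psi_i=\vartheta(\beta)\,\chi\Big(\frac{\alpha}{\delta_k},\frac{y}{\delta_k}\Big)\,
w_i\circ\Lambda_k,\qquad
\Lambda_k(\alpha,\beta,y)=(16^k\alpha,\beta,4^ky). \label{E:psi}
\end{equation}
The functions $w_i\circ\Lambda_k$ still solve the free wave equation, and the
$\psi_i$ are tame. Having compact support, $\psi_i$ is the retarded potential
of the density $\Box\psi_i$.

Let us locate this density. Denote by $E$ the union of the closed balls of
radius $2r$ about the ends of $\sigma$. A point of $\supp\psi_i$ with
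$\beta\notin[\beta_-,\beta_+]$ is within $\sqrt2\,r+\delta_k<2r$ of an end, so it
lies in $E$. The other points of the support are within $\delta_k$ of $\sigma$,
and $\vartheta=1$ near them. Outside $E$, therefore, every term of $\Box\psi_i$
contains a derivative of $\chi$. On the support of such a term
\[
|(16^k\alpha,4^ky)|\geq4^k\delta_k/2=r2^{k-3},
\]
and the rapid decay of $w_i$ makes the term negligible.

Finally, suppose that $|z-p|\leq c_016^{-k}$ with a small $c_0$. Then both
cutoffs equal $1$ near $z$, and
$J_z\psi_i=(J_{\Lambda_kz}w_i)\circ\Lambda_k$ with $|\Lambda_kz|\leq c_0$.
Composition with $\Lambda_k$ is an automorphism of $\cP$. Its inverse is bounded
uniformly in $k$, since $\|\Lambda_k^{-1}\|\leq1$. This establishes the
following.

\begin{proposition}\label{P:packets}
The real functions (\ref{E:psi}) have the following properties, with constants
independent of $\sigma$ and $p$.
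\begin{enumerate}
\item[(a)] $\supp\psi_i\subset(\sigma+B(\delta_k))\cup E$.
\item[(b)] $\psi_i$ is tame on $\R^d$, and $\Box\psi_i$ is negligible on
$\R^d\setminus E$.
\item[(c)] For $|z-p|\leq c_016^{-k}$, the map
$(c_1,\dots,c_I)\mapsto\sum c_iJ_z\psi_i$ is an isomorphism of $\R^I$ onto $\cP$
whose inverse is bounded uniformly in $k$ and $z$.
\end{enumerate}
\end{proposition}

\section{Constructing exact solutions supported near a web}\label{S:web}

Let the space-time $M$ be either $\R^d$ or $\T^d$, and let $G\subset M$ be the
open set on which we want to solve (\ref{E:wave}). A nonempty compact set
$W\subset M$ is a \textbf{web} relative to $G$ if there is a compact set
\[
K\subset\inte W\cup(M\setminus\overline G)
\]
such that $W$ is a union of null segments with both ends in $K$. On the torus
we also require these segments to have length at most $1/4$. The packets of
Proposition~\ref{P:packets} then have supports of diameter less than $1/2$ and
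can be regarded as functions on $M$.

Fix a web $W$ and any $r\in(0,1/20]$ so small that
\begin{equation}
K+B(4r)\subset\inte W\cup(M\setminus\overline G). \label{E:r}
\end{equation}
Put $\rho(z)=\dist(z,W)$, $U=\{\rho<r\}$, and $r_k=r(1-2^{-k})$. The set
$G\cap U$ is the union of the layers
\[
Z_0=G\cap W,\qquad Z_k=G\cap\{r_{k-1}<\rho\leq r_k\},\quad k\geq1 .
\]
Let $Y_k$ be the $\delta_k$-neighborhood of $Z_k$. We first construct an
approximate solution and then correct it without changing its zero set.

\subsection{A random superposition of packets}

The set $W_k=W+B(r_k)$ is a union of translates of the segments of $W$, with
ends in $K+B(r)$. Choose a $c_016^{-k}$-dense finite subset $N_k$ of $W_k$ of
tame cardinality. For each $p\in N_k$ choose one of these segments passing
through $p$, and let $\psi_{k,p,i}$ be the packets of
Proposition~\ref{P:packets}. Set
\begin{equation}
v=\sum_{k=0}^\infty A_k\sum_{p\in N_k}\sum_{i=1}^Ic_{k,p,i}\,\psi_{k,p,i},
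\qquad A_k=2^{-k^2},\qquad c_{k,p,i}\in[-1,1]. \label{E:series}
\end{equation}
The inner sums are tame, so the series converges in $C^\infty(M)$. The packets
with index $k$ are supported in $\{\rho<r_{k+1}\}\cup(K+B(3r))$. By
(\ref{E:r}), $v$ vanishes with all its derivatives on $G\setminus U$.

For $k\geq2$, the set $Y_k$ does not meet $K+B(3r)$, again by (\ref{E:r}).
Moreover, $\rho>r_{k-2}$ on $Y_k$. Hence only packets with index $j\geq k-2$
contribute to $v$ on $Y_k$, and their densities are negligible there. The ratio
$A_{k-2}/A_k$ is tame, and $A_j/A_k\leq2^{-(j-k)^2}$ for $j\geq k$. Writing
$v_k=v/A_k$, we conclude that
\begin{equation}
v_k\ \text{is tame on }Y_k,\qquad \Box v_k\ \text{is negligible on }Y_k,
\label{E:upper}
\end{equation}
uniformly in the coefficients $c_{k,p,i}$.

We also need a lower bound. Let $\nabla f=(\partial_tf,-\nabla_xf)$ be the
Lorentzian gradient, and define the vector field $X_k$ by
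$X_kf=\langle\nabla v_k,\nabla f\rangle$. Then
$X_kv_k=\langle\nabla v_k,\nabla v_k\rangle$, and by induction
\begin{equation}
X_k^jv_k=2\,v_k^{(j)}(\nabla v_k,\dots,\nabla v_k)+Q_j,\qquad j\geq2.
\label{E:triangular}
\end{equation}
Here $v_k^{(j)}$ is the $j$-th differential, and $Q_j$ is a polynomial in the
derivatives of $v_k$ of order less than $j$.

Let the coefficients in (\ref{E:series}) be independent random variables,
uniformly distributed on $[-1,1]$. Below, $B_k\geq1/\delta_k$ denotes a
non-random tame sequence that may grow from line to line. By (\ref{E:upper}) we
may assume that it bounds, on $Y_k$, the norm of $J_zv_k$ and the first
derivatives of $\nabla v_k$ and of $X_k^jv_k$, $0\leq j\leq m$.

Fix $z\in Z_k$ and a point $p\in N_k$ with $|z-p|\leq c_016^{-k}$. Condition on
all coefficients except $c_{k,p,1},\dots,c_{k,p,I}$. By
Proposition~\ref{P:packets}(c), the polynomial $J_zv_k$ is then distributed on a
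translate of $\cP$ with uniformly bounded density, and it stays in a ball of
radius $B_k$. Since $\cP_0\oplus\cP_1$ consists of all affine functions and has
dimension $d+1$, we obtain
\begin{equation}
\operatorname{Prob}\big\{|v_k(z)|+|\nabla v_k(z)|\leq2\eta\big\}
\leq B_k\eta^{d+1},\qquad0<\eta<1. \label{E:prob1}
\end{equation}
Apply this at the points of an $\eta/(2B_k)$-dense subset of $Z_k$. After
enlarging $B_k$, the number of points needed is at most $B_k\eta^{-d}$. Thus,
outside an event of probability at most $B_k\eta$,
\begin{equation}
|v_k|+|\nabla v_k|>\eta\qquad\text{everywhere on }Z_k. \label{E:first}
\end{equation}
We take $\eta=\eta_k=2^{-k-3}/B_k$. Note that $1/\eta_k$ is tame.

Next, for $b\in\R^d$ the functional $P\mapsto P(b)$ on $\cP_j$ has norm at least
a positive constant times $|b|^j$. Indeed, for $b\neq0$ it does not vanish on
$(\xi\cdot z)^j$ if $\xi$ is a null vector with $\xi\cdot b\neq0$, and the unit
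sphere is compact. Suppose that the components of $J_zv_k$ of degree less than
$j$ are fixed and $|\nabla v_k(z)|\geq\eta_k/2$. By (\ref{E:triangular}), the
inequality $|X_k^jv_k(z)|\leq2\varepsilon$ then confines the component of degree
$j$ to a slab of width $O(\varepsilon\eta_k^{-j})$. Integrating over the
components of degree $m,m-1,\dots,0$ in this order, and recalling that
$m-1=d+1$, we get
\begin{equation}
\operatorname{Prob}\big\{|\nabla v_k(z)|\geq\eta_k/2\ \text{ and }\
|X_k^jv_k(z)|\leq2\varepsilon\ \text{ for }2\leq j\leq m\big\}
\leq B_k\varepsilon^{d+1}. \label{E:prob2}
\end{equation}

Let $\varepsilon\leq\eta_k/4$, and assume that (\ref{E:first}) holds. If at some
point of $Z_k$ we had $|X_k^jv_k|\leq\varepsilon$ for all $0\leq j\leq m$, then
$|\nabla v_k|\geq3\eta_k/4$ at that point. The event in (\ref{E:prob2}) would
then occur at a point of a fixed $\varepsilon/B_k$-dense subset of $Z_k$. As
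before, this has probability at most $B_k\varepsilon$. Take
$\varepsilon=\varepsilon_k=\min(\eta_k/4,\,2^{-k-3}/B_k)$.

The total probability of all the excluded events is at most
$\sum_k2\cdot2^{-k-3}=1/2$. We have arrived at the following statement.

\begin{proposition}\label{P:random}
The coefficients in (\ref{E:series}) can be chosen so that (\ref{E:upper}) holds
and
\begin{equation}
q_k\equiv\sum_{j=0}^m(X_k^jv_k)^2\geq\varepsilon_k^2\quad\text{on }Z_k,
\qquad k\geq0, \label{E:lower}
\end{equation}
where $\varepsilon_k>0$ and $1/\varepsilon_k$ is tame.
\end{proposition}

\subsection{Absorbing the density into the potential}

Fix such coefficients. We cannot simply put $V=-\Box v/v$, since $v$ has zeros.
Instead, we look for smooth functions $g$ and $b$ with
\begin{equation}
\Box v=\langle\nabla v,\nabla g\rangle+vb\qquad\text{in }G. \label{E:gauge}
\end{equation}

Choose a smooth partition of unity $\{\zeta_k\}$ on $U$, with $\zeta_0$
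supported in $\{\rho<r_1\}$ and $\zeta_k$ supported in
$\{r_{k-1}<\rho<r_{k+1}\}$ for $k\geq1$. Mollifying the characteristic functions
of sublevel sets of $\rho$ and taking differences gives such a partition that is
tame. Note that $G\cap\supp\zeta_k\subset Z_k\cup Z_{k+1}$.

We have $v_k=2^{-2k-1}v_{k+1}$, and $X_k^jv_k$ is homogeneous of degree $j+1$ in
$v_k$. Therefore (\ref{E:upper}) and (\ref{E:lower}) show that $q_k>0$ on
$G\cap U$. They also show that, on $Z_k\cup Z_{k+1}$, the functions $v_k$ and
$1/q_k$ are tame and $\Box v_k$ is negligible. Consequently, the functions
\[
a_{k,j}=\frac{\zeta_k\,\Box v_k\cdot X_k^jv_k}{q_k},\qquad0\leq j\leq m,
\]
are smooth and negligible on $G$, and $\zeta_k\Box v_k=\sum_ja_{k,j}X_k^jv_k$.

For any vector field $X$ and functions $a$ and $f$, the Leibniz rule gives the
telescoping identity
\[
a\,X^jf=X\Big(\sum_{i=0}^{j-1}(-1)^i(X^ia)(X^{j-1-i}f)\Big)+(-1)^j(X^ja)f .
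\]
Hence $\zeta_k\Box v_k=X_kg_k+v_kb_k$, where
\[
g_k=\sum_{j=1}^m\sum_{i=0}^{j-1}(-1)^i(X_k^ia_{k,j})(X_k^{j-1-i}v_k),\qquad
b_k=\sum_{j=0}^m(-1)^jX_k^ja_{k,j}.
\]
These functions are negligible and supported in $\supp\zeta_k$. Multiplication
by $A_k$ yields $\zeta_k\Box v=\langle\nabla v,\nabla g_k\rangle+vb_k$. The series
$g=\sum g_k$ and $b=\sum b_k$ converge in $C^\infty(G)$. They satisfy
(\ref{E:gauge}) on $G\cap U$, and on $G\setminus U$ both sides of
(\ref{E:gauge}) vanish.

Now put $u=ve^{-g/2}$. By (\ref{E:gauge}),
\begin{align*}
\Box u&=e^{-g/2}\Big(\Box v-\langle\nabla v,\nabla g\rangle-\tfrac12v\,\Box g
+\tfrac14v\langle\nabla g,\nabla g\rangle\Big)\\
&=\Big(b-\tfrac12\Box g+\tfrac14\langle\nabla g,\nabla g\rangle\Big)u .
\end{align*}
The last factor in parentheses is real and smooth on $G$ and vanishes outside
$U$; we call it $-V$. By (\ref{E:lower}), $v$ does not vanish identically on any
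open subset of $G\cap U$. This completes the proof of our basic existence
result.

\begin{theorem}\label{T:web}
Let $W$ be a web relative to $G$, and let $U$ be its open $r$-neighborhood, with
$r>0$ sufficiently small. Then there are real functions $u,V\in C^\infty(G)$,
vanishing on $G\setminus U$, such that $\Box u+Vu=0$ in $G$ and $u$ does not
vanish identically on any nonempty open subset of $G\cap U$.
\end{theorem}

The simplest web consists of parallel segments. Take $G=\{|t|<1\}$ and the null
vector $\ell=(1,0,1,0,\dots,0)$. Let $W$ be the union of the segments
$(0,x)+[-2,2]\ell$ with $0\leq x_1\leq1$ and $|x_i|\leq1$ for $i\geq2$. After a
translation by $r$ in $x_1$, we obtain a real-valued version of the example of
\cite{AB} for the wave operator.

\begin{corollary}
There are real $C^\infty$ functions $u$ and $V$ near the origin of $\R^{1+n}$
such that $\Box u+Vu=0$ and the support of $u$ coincides there with
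$\{x_1\geq0\}$.
\end{corollary}

\section{Convex and periodic geometries}\label{S:geom}

It remains to find webs that avoid the observed set although no complete light
ray does.

\subsection{Convex domains}

Let $\Omega\subset\R^n$ be a bounded convex open set with diameter $D$ and
circumradius $R$. We take $[-h,h]$, with $h=T/2$, as the time interval. Let
$\mathcal{X}$ be the space of functions
\[
u\in C([-h,h];H^1(\R^n))\cap C^1([-h,h];L^2(\R^n))
\]
that vanish for $x\notin\overline\Omega$ and have $\Box u\in L^2$. By an
invisible solution we now mean a solution of (\ref{E:wave}) in
$(-h,h)\times\R^n$ that belongs to $\mathcal{X}$. If $\partial\Omega$ is smooth,
these are the finite energy solutions in $\Omega$ with zero lateral Cauchy data,
extended by zero.

\subsubsection{Times exceeding the diameter}

We first check that for $T>D$ invisible solutions are exceptional. For smooth
domains this also follows from \cite{BLR}. The half-time argument of \cite{DK},
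in which each Radon projection is reached from the nearer end of its support,
gives a direct proof.

\begin{proposition}\label{P:generic}
Let $T>D$ and $V\in L^\infty$. The invisible solutions for the potential
$\lambda V$ form a space of finite dimension. This space is trivial for all
$\lambda$ outside a discrete subset of $\mathbb{C}$, and in particular for
$\lambda=0$.
\end{proposition}

\begin{proof}
We claim that $\|u\|_{H^1}\leq C\|\Box u\|_{L^2}$ on $\mathcal{X}$. By mollifying
in $x$, which slightly enlarges $\Omega$, we may assume that $u$ is smooth in
$x$. Let $F=\Box u$, and let
$\mathcal{R}u(t,s,e)=\int u(t,x)\delta(s-e\cdot x)\,dx$ be the Radon transform.
The functions $f_\pm=(\partial_t\pm\partial_s)\mathcal{R}u$ satisfy
$(\partial_t\mp\partial_s)f_\pm=\mathcal{R}F$, so that
\[
f_\pm(0,s,e)=f_\pm(\tau,s\mp\tau,e)-\int_0^\tau\mathcal{R}F(t,s\mp t,e)\,dt,
\qquad|\tau|\leq h.
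\]
They vanish unless $|s-s_0(e)|\leq D/2$, where $s_0(e)$ is the midpoint of the
projection of $\Omega$ on the direction $e$. For $s-s_0>D/2-h$ we choose $\tau$
so that $s\mp\tau=s+h$. For $s-s_0<h-D/2$ we choose it so that $s\mp\tau=s-h$. In
both cases the first term on the right is zero. The two half-lines overlap
because $h>D/2$, and a partition of unity in $s-s_0$ gives
\[
\|f_\pm(0,\cdot,e)\|_{H^{(n-1)/2}}\leq
C\int_{-h}^h\|\mathcal{R}F(t,\cdot,e)\|_{H^{(n-1)/2}}\,dt .
\]
For functions supported in a fixed ball, the norm of $\mathcal{R}f$ in
$L^2(\mathbb{S}^{n-1};H^{(n-1)/2}(\R))$ is equivalent to $\|f\|_{L^2}$
\cite[Theorem II.5.1]{Nat}. Since
$\mathcal{R}\nabla_xu=e\,\partial_s\mathcal{R}u$, the energy norm of $u$ at $t=0$
is at most $C\|F\|_{L^2}$. The energy and Poincar\'e inequalities prove the
claim.

Extend the inverse of $\Box:\mathcal{X}\to L^2$ by continuity to the closure of
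the range, and by zero to its orthogonal complement. By the claim and Rellich's
theorem, this gives a compact operator $\mathcal{K}$ on $L^2$. An invisible
solution satisfies $u=-\lambda\mathcal{K}(Vu)$, and the spectral theory of
compact operators finishes the proof.
\end{proof}

\subsubsection{The exact threshold}

We now show that exceptional potentials do exist whenever $T<2R$.

Assume that $h<R$, and place the origin at the center of the smallest ball
containing $\overline\Omega$. This center lies in the convex hull of the points
where the sphere touches $\overline\Omega$; otherwise a small shift would reduce
the radius. So there are distinct unit vectors $e_1,\dots,e_N$, $N\geq2$, and
numbers $\mu_i>0$ with
\[
Re_i\in\overline\Omega,\qquad\sum_{i=1}^N\mu_ie_i=0 .
\]
By convexity, the segments $[0,R]e_i$ lie in $\overline\Omega$. A homothety with
ratio slightly less than $1$, centered at a point of $\Omega$, moves them into
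$\Omega$. After a translation we may thus assume that
\begin{equation}
[0,h_2]e_i\subset\Omega\quad\text{for all }i,\qquad\text{for some }h_2>h.
\label{E:star}
\end{equation}
Fix $h_1\in(h,h_2)$ and put $G=\{|t|<h_1\}$.

Denote by $\ell_j$, with $j$ taken modulo $2N$, the null vectors
\[
(1,e_1),\dots,(1,e_N),\ (-1,e_N),\dots,(-1,e_1),
\]
and give $(\pm1,e_i)$ the weight $\mu_i$. Calling the weight of $\ell_j$ again
$\mu_j$, we have $\sum\mu_j\ell_j=0$. For small $\varepsilon>0$ the points
\[
p_1=0,\qquad p_{j+1}=p_j+\varepsilon\mu_j\ell_j
\]
are therefore the vertices of a closed polygon. The half-ray issuing from $p_j$
in the direction $\ell_j$ passes through the starting point $p_{j+1}$ of the next
one. Consecutive vectors $\ell_{j-1}$ and $\ell_j$ are null and not parallel, so
\begin{equation}
\langle\ell_{j-1},\ell_j\rangle\neq0. \label{E:transv}
\end{equation}

To obtain a web we have to thicken this configuration. Let $\mathcal{L}_j$ be
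the set of null vectors $\ell$ that have the same time component as $\ell_j$ and
satisfy $|\ell-\ell_j|\leq\varepsilon$. Define
\begin{align*}
\Sigma_{j+1}&=\{p_j+s\ell:\ \ell\in\mathcal{L}_j,\
\varepsilon\mu_j/2\leq s\leq2\varepsilon\mu_j\},\\
W&=\bigcup_j\{z+s\ell:\ z\in\Sigma_j,\ \ell\in\mathcal{L}_j,\ 0\leq s\leq h_2\}.
\end{align*}
The set $\Sigma_j$ is a compact piece of the light cone with vertex $p_{j-1}$.
Near $p_j$ it is a smooth hypersurface, with tangent hyperplane
$\{\langle\ell_{j-1},\cdot\rangle=0\}$ at $p_j$. By (\ref{E:transv}), for small
$\varepsilon$ every $\ell\in\mathcal{L}_j$ is transversal to this hyperplane. For
such $\ell$, the map $(z,s)\mapsto z+s\ell$ from $\Sigma_j\times(0,h_2)$ to $W$ is
a local diffeomorphism into $\R^d$ at each point $(p_j,s)$. It follows that
\[
\Sigma_{j+1}\subset\inte W\qquad\text{for all }j .
\]
Thus the starting points of the segments forming $W$ fill a compact subset of
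$\inte W$. Their other ends fill a compact set on which
$|t|\geq h_2-O(\varepsilon)>h_1$. Hence $W$ is a web relative to $G$. It contains
the origin. Its projection to $\R^n$ lies within $O(\varepsilon)$ of the segments
(\ref{E:star}), and so is a compact subset of $\Omega$.

\begin{theorem}\label{T:convex}
\textbf{The exact observation time.} Let $\Omega\subset\R^n$, $n\geq2$, be a
bounded convex open set with circumradius $R$.
\begin{enumerate}
\item[(i)] If $T<2R$, there are real functions
$u,V\in C^\infty([-h,h]\times\R^n)$, vanishing for $x$ outside a compact subset
of $\Omega$, such that $\Box u+Vu=0$ and $u\not\equiv0$.
\item[(ii)] If $T\geq2R$, then for every $V\in L^\infty$ the only invisible
solution is zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is Theorem~\ref{T:web}, applied with a small $r$ to the web just
constructed.

Part (ii) is essentially classical; we include the argument in order to cover
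the endpoint. We use H\"ormander's uniqueness theorem
\cite[Theorem 28.3.4]{H4} in the following form. Let $\phi$ be a real smooth
function such that, at a point $z_0$, $\langle\nabla\phi,\nabla\phi\rangle\neq0$
and $\phi''(\ell,\ell)>0$ for all null $\ell$. Then an $H^1$ solution of
(\ref{E:wave}) with $V\in L^\infty$ that vanishes on $\{\phi>\phi(z_0)\}$ near
$z_0$ vanishes in a neighborhood of $z_0$.

Let $\Omega\subset\{|x|\leq R\}$, and restrict an invisible solution $u$ to
$|t|\leq R$. For $0<\gamma<1$ put $\phi=|x|^2-\gamma t^2$. Suppose that the
maximum of $\phi$ on $\supp u$ exceeds $(1-\gamma)R^2$. Then it is attained at a
point with $|t|<R$. At this point
\[
\langle\nabla\phi,\nabla\phi\rangle=4(\gamma^2t^2-|x|^2)<0,\qquad
\phi''(\ell,\ell)=(1-\gamma)|\ell|^2>0\quad\text{for null }\ell,
\]
which contradicts the quoted theorem. Letting $\gamma\to1$, we find that
$\supp u\subset\{|x|\leq|t|\}$. By continuity in time, $u(0,\cdot)$ and
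$u_t(0,\cdot)$ are $L^2$ functions supported at one point. They vanish, and the
energy inequality gives $u=0$.
\end{proof}

In particular, let $\Omega$ be smooth and strictly convex with $D<2R$, for
instance a slightly rounded equilateral triangle. For every $T\in(D,2R)$ the
geometric control condition holds. Nevertheless, for the potential of
Theorem~\ref{T:convex}(i), equation (\ref{E:wave}) is not even approximately
controllable from the whole boundary.

\subsection{Flat tori}

In a convex domain uniqueness is restored by waiting long enough. On the torus
even this fails.

\subsubsection{The observation region}

Fix $\varepsilon\in(0,1/100)$ and put $\delta=\varepsilon/(10n)$. Choose a finite
$\delta$-dense set of sites in $\T^n$ with the following property: for any $n$
disjoint pairs of sites, and any lifts of them to $\R^n$, the $n$ differences
are linearly independent. This excludes countably many proper algebraic
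conditions, so it can be achieved by a small perturbation of a $\delta/2$-dense
set.

Let $C_a$ be the closed Voronoi cell of the site $a$. It is a convex polytope
lying within distance $\delta$ of $a$. For $0<\theta\leq1$ define
\[
\omega_\theta=\bigcup_a\inte\big(a+\theta(C_a-a)\big).
\]
This open set has measure $\theta^n$.

Every straight segment of length $\varepsilon$ meets $\omega_1$. Otherwise its
lift to $\R^n$ would be covered by finitely many of the sets $C_a\cap C_{a'}$,
$a\neq a'$. Choose on it $n$ subsegments of length $\delta$ at mutual distances
at least $5\delta$. Each of them has two points in one set $C_a\cap C_{a'}$, so
the direction of the segment is orthogonal to $a-a'$. The sites $a$ and $a'$ are
within $\delta$ of the subsegment. Hence the $n$ pairs obtained in this way are
disjoint, also as subsets of the torus. The direction is then orthogonal to $n$
independent vectors, which is impossible.

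The segments of length $\varepsilon$ form a compact set, and those meeting
$\omega_\theta$ form an open subset that increases with $\theta$. So we can fix
$\theta<1$ such that $\theta^n>1-\varepsilon$ and every such segment meets
$\omega\equiv\omega_\theta$.

\subsubsection{The invisible periodic wave}

Take $\theta'\in(\theta,1)$ and put $S=\T^n\setminus\omega_{\theta'}$. The convex
sets $C_a'=a+\theta'(C_a-a)$ are compact and pairwise disjoint. Choose
$\kappa\in(0,\delta)$ so that their mutual distances exceed $3\kappa$, and let
\[
K_0=\{x:\dist(x,\omega_{\theta'})\geq\kappa\}.
\]
This is a compact subset of $\inte S$.

A point $x\in S\setminus K_0$ is within $\kappa$ of exactly one $C_a'$ and is not
interior to it. Since $C_a'$ is convex and $n\geq2$, some line through $x$ misses
$\inte C_a'$. In a local chart, this line meets the closed
$\kappa$-neighborhood of $C_a'$ in a segment of length at most $4\delta$. The
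segment lies in $S$ and has both ends in $K_0$. For every $t$ it is the
projection of a null segment through $(t,x)$ of length less than $1/4$.

Points of $\T\times K_0$ are degenerate null segments. Therefore $W=\T\times S$ is
a web relative to $G=\T^{d}$, with $K=\T\times K_0$. Applying
Theorem~\ref{T:web} with $r<\dist(S,\omega)$, we obtain our last result.

\begin{theorem}\label{T:torus}
\textbf{Failure of uniqueness in infinite time.} Let $n\geq2$ and
$\varepsilon>0$. There is an open set $\omega\subset\T^n$ of measure greater than
$1-\varepsilon$ that meets every geodesic segment of length $\varepsilon$ and has
the following property. There are real functions
$u,V\in C^\infty(\R\times\T^n)$, periodic in $t$ with period $1$, such that
\[
\Box u+Vu=0,\qquad u\not\equiv0,\qquad u=0\ \text{ on }\R\times\omega .
\]
\end{theorem}

\begin{remark}
The same $u$ solves $\Box u+a(x)u_t+Vu=0$ for every damping coefficient $a$
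vanishing outside $\omega$, so no such damping makes all solutions decay. We
have treated only flat metrics and waves that stay away from boundaries. An
infinite-time example in a bounded Euclidean domain would require reflected
packets, and we do not construct one here.
\end{remark}

\end{document}
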